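# Modular completions in every genus: Green currents of special cycles on orthogonal Shimura varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bringmann, Ehlen and Schwagenscheidt completed the generating series of weight two modular forms with poles at CM points to a smooth modular form in two variables. We extend their theorem to special cycles of every codimension r, for every even lattice of signature (n,2). The completion is a smooth Siegel modular form of genus r. For n>2r it exists unconditionally and has a canonical normalization. For n≤2r it exists modulo a finite-dimensional defect. The defect vanishes in the case of the original theorem, but we show that it does not always vanish.

## 1. Introduction

### 1.1. Known results

Let 𝒬₋d be the set of integral binary quadratic forms Q=[a,b,c] of discriminant −d. For z=x+iy put Q_z=(a|z|²+bx+c)/y. Define

$$F_d=-2i\sum_{Q\in \mathrm{SL}_2(\mathbb Z)\backslash\mathcal Q_{-d}}\frac1{\omega_Q}\frac{j'(z)}{j(z)-j(z_Q)}\ \ (d>0),\qquad \widetilde F_d=-2\sum_{0\ne Q\in\mathcal Q_{-d}}\frac{Q_z}{Q(z,1)}e^{-4\pi v|Q(z,1)|^2/y^2}.$$

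Here z_Q is the CM point of Q and ω_Q is the order of its stabilizer in PSL₂(ℤ). Put F₀=(2π/3)E₂\* and F_d=0 for d<0. (The constant in F₀ is that of [BES, §5]; the introduction there prints 2π/6.) The main theorem of [BES] says that

$$A^*(\tau,z)=\sum_d(F_d+\widetilde F_d)\,e(d\tau),\qquad \tau=u+iv,$$

is smooth and modular, of weight 3/2 in τ and weight 2 in z.

The coefficients of A\* are derivatives of differences of two Green functions. Ehlen and Sankaran [ES] proved modularity of such differences, for each fixed z, for special divisors in signature (n,2). Funke and Hofmann [FH] did the same for U(p,q). These results all concern genus one.

Several related results are known in higher genus or codimension.

- Garcia and Sankaran [GS] constructed the Green currents that generalize the terms F̃_d. On compact Shimura varieties they related the integrals of these currents to derivatives of Eisenstein series.
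- For compact varieties, Sankaran [Sa] proved Jacobi modularity of Fourier–Jacobi coefficients of the arithmetic generating series, and Cai, Tian and Yin [CTY] constructed harmonic automorphic Green currents.
- Christensen [Ch] found Siegel completions of series of linking numbers in real hyperbolic manifolds.

To my knowledge, no analogue of the theorems of [BES] and [ES] was known in genus r≥2.

### 1.2. The main theorem

Let L be an even lattice of signature (n,2), n≥1, with dual L′ and Q(x)=½(x,x). Put V=L⊗ℝ and k=1+n/2. Let D be the associated Hermitian domain. Let Γ⊂O(L) be a subgroup of finite index that preserves D and acts trivially on L′/L, and put X=Γ∖D.

Write A^{p,q} and 𝒟^{p,q} for the Γ-invariant smooth forms and currents on D. Results on manifolds apply to X by passing to a neat normal subgroup and averaging. Put κ=i/2π and dd^c=κ∂∂̄. Let Ω be the Chern form of the dual tautological bundle, so that −Ω is a Kähler form.

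The group G_r=Mp_{2r}(ℤ) acts on W_r=ℂ[(L′/L)^r] by the unitary Weil representation ρ_r. For W_r-valued objects on the Siegel half-space ℍ_r, *modular* refers to G_r and ρ_r. Let M_k denote the space of holomorphic such forms of weight k. Write τ=u+iv, q^T=e(tr Tτ) and Q(x)=½((x_i,x_j)). Kudla's special cycles are the currents

$$Z_T=\sum_{x\in (L')^r,\ Q(x)=T}\delta_{D_x}\,\Omega^{r-\operatorname{rk}x}\,\mathfrak e_x,\qquad D_x=\{z\in D: z\perp x_1,\dots,x_r\}.$$

Section 3 defines explicit currents ξ_T(v)∈𝒟^{r−1,r−1}⊗W_r. For nonsingular T they are the Green forms of [GS].

Green currents are taken modulo im ∂+im ∂̄, as usual. Precisely, let ℰ_r be the closure of ∂A^{r−2,r−1}+∂̄A^{r−1,r−2} in A^{r−1,r−1}, and let E_r=A^{r−1,r−1}/ℰ_r, a Fréchet space. We write ≡ for congruence of currents modulo ℰ_r+∂𝒟+∂̄𝒟.

For r=1 this is equality. For r≤n−2, and in particular for n>2r, it is exactly congruence modulo ∂𝒟+∂̄𝒟 (Lemma 11). By [GiSo, Thm. 1.2.2], a smooth form in ∂𝒟+∂̄𝒟 lies in ∂A+∂̄A. So congruent smooth forms have the same class in E_r.

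**Theorem 1.** For every L and every r≥1 there exist

- currents g_T∈𝒟^{r−1,r−1}⊗W_r, independent of v and zero unless T≥0,
- a smooth function B: ℍ_r→A^{r−1,r−1}⊗W_r, modular of weight k,
- a finite-dimensional subspace N⊂E_r with dd^cN=0,

with the following properties.

**(a)** H_T=dd^c g_T+Z_T is a smooth harmonic form, and ΣH_Tq^T is a holomorphic modular form of weight k.

**(b)** The Fourier series B=ΣB_T(v)q^T converges in C^∞(ℍ_r×D), and

$$B_T(v)\equiv \xi_T(v)-g_T \pmod N\qquad\text{for all }T\text{ and }v.$$

**(c) If n>2r, then N=0.** In this case one may also require, in each genus j≤r, that

- the class of B in E_j is orthogonal to cusp forms;
- g_{T⊕0}≡ιg_T∧Ω, where ι𝔢_μ=𝔢_{(μ,0)} and g=0 in genus zero.

These conditions and (b) determine the g_T up to ≡.

**(d)** In general, dim N≤dim 𝒪, where 𝒪 is a space defined in §6.2 from holomorphic modular forms alone. If r=1 and N=0, then B is jointly real analytic.

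Thus for n>2r the series Σ(ξ_T(v)−g_T)q^T is a smooth Siegel modular form modulo im ∂+im ∂̄. Its integral against any closed compactly supported form of complementary type is exactly modular. Applying ∂ gives the direct analogue of A\*. When n>2r≥4 the variety X is never compact.

**Corollary 2.** For the lattice of [BES] and r=1 one has 𝒪=0, and A\*=−2i∂_zB in scalar notation. Hence [BES, Theorem 1.1] follows from Theorem 1, and A\* is real analytic.

**Proposition 3.** For L=ℤ³ with Q=x₁x₂−6x₃² and r=1, Theorem 1 cannot hold with N=0.

I do not determine all lattices with n≤2r for which N can be taken to be zero. For r≥2 the g_T are constructed, and characterized when n>2r, but not given by a closed formula.

**Method.** As in [ES] and [BES], we invert the lowering operator. In genus r≥2 this is an overdetermined ∂̄-system whose right-hand side is not square integrable in general. (Compare [WR], which treats certain genus two forms and allows poles.) We prove the integrability condition in §2. We then build a solution near the boundary from the solutions in lower genus, and remove the error by Hörmander's estimate. The transgression idea in §§2–3 comes from [KM2] and [GS].

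## 2. Local identities

For z∈D write x=x₊+x₋ with x₋∈z and x₊⊥z, and let (x,x)_z be the majorant. A vector x∈V defines a holomorphic section s_x: Z↦(x,Z) of the dual tautological bundle. Normalize the metric by

$$|s_x|^2=-4\pi Q(x_-)=\pi(x,x)_z-2\pi Q(x).\tag{1}$$

For x∈V^r write s_i=s_{x_i} and a_i=∇s_i in a local unitary frame. For a real r×r matrix M put

$$h_M=\sum M_{ij}s_i\bar s_j,\quad \alpha_M=\sum M_{ij}a_i\bar s_j,\quad \tilde\alpha_M=\sum M_{ij}s_i\bar a_j,\quad \sigma_M=\kappa\sum M_{ij}a_i\bar a_j .$$

Then ∂h_M=α_M, ∂̄h_M=α̃_M and dd^c h_M=σ_M−h_MΩ. Hence ∂σ_M=α_MΩ. For v>0 put

$$S_j=e^{-h_v}\sigma_v^j/j!,\qquad P_j=\sum_{l=0}^j\Omega^{j-l}S_l,\qquad U_j(M)=\sigma_MP_{j-1}-h_MP_j,$$

with S_j=P_j=0 for j<0. Let **d** be the exterior derivative in v, and **d**_w the derivative in the symmetric direction w. Then

$$P_j=S_j+\Omega P_{j-1},\qquad \partial P_j=-\alpha_vS_j,\qquad \mathbf d_wP_j=U_j(w).\tag2$$

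Define the Kudla–Millson form φ, and a 1-form ν in the variable v, by

$$\varphi(x,v)=P_r,\qquad \nu(x,v)(w)=\operatorname{tr}(v^{-1}w)P_{r-1}-\sigma_wP_{r-2}.$$

For r=0 put φ=1 and ν=0. These forms are *covariant*: for A∈GL_r(ℝ), replacing x by xA has the same effect as replacing v,w by AvAᵗ,AwAᵗ.

Put σ_i=κa_iā_i. Since σ_i²=0, for v=1 and w=diag(w_i) we have

$$\varphi=\prod_i e^{-|s_i|^2}(\Omega+\sigma_i),\qquad \nu(w)=e^{-h_1}\sum_iw_i\prod_{j\ne i}(\Omega+\sigma_j).\tag3$$

**Lemma 4.**

(i) φ is closed on D, and **d**φ=−dd^cν.

(ii) We have $\mathbf d\nu(w,w')=\partial\mu(w,w')-\bar\partial\,\overline{\mu(w',w)}$, where

$$\mu(w,w')=\kappa\big(\operatorname{tr}(v^{-1}w')\tilde\alpha_wP_{r-2}-\tilde\alpha_{wv^{-1}w'}P_{r-2}-\sigma_{w'}\tilde\alpha_wP_{r-3}\big).$$

(iii) Let x=yM, with y∈V^j, j<r, and M a j×r matrix of rank j. Put v′=MvMᵗ. Then

$$\varphi(x,v)=\varphi(y,v')\Omega^{r-j},\qquad \nu(x,v)=\nu(y,v')\Omega^{r-j}+\mathbf d\log\frac{\det v}{\det v'}\;\varphi(y,v')\Omega^{r-j-1}.$$

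*Proof.* (i) For r=1, closedness follows from (2) and its conjugate. Also

$$dd^ce^{-h_v}=e^{-h_v}(-\sigma_v+h_v\Omega+h_v\sigma_v)=-v\,\partial\varphi/\partial v.$$

The general case follows from covariance and (3).

(ii) By covariance take v=1. Work in the free graded-commutative algebra on s_i, s̄_i, a_i, ā_i, Ω, treating e^{−h₁} as a scalar. Let I be the odd derivation that sends ā_i to s̄_i and kills the other generators. Then Iα̃_M=h_M and Iσ_M=−κα_M. By (2),

$$U_j(M)=\kappa\,\partial(\tilde\alpha_MP_{j-1})-I(\tilde\alpha_MS_j).\tag4$$

The element α̃_wS_{r−1} has top degree in the ā_i. So the even derivation ā_i↦Σ_j w′_{ij}ā_j acts on it by tr w′. This gives

$$\operatorname{tr}(w')\,\tilde\alpha_wS_{r-1}=\tilde\alpha_{ww'}S_{r-1}+\sigma_{w'}\tilde\alpha_wS_{r-2}.$$

Apply I to this identity and use (4) three times. The result is

$$\operatorname{tr}(w')U_{r-1}(w)-\sigma_{w'}U_{r-2}(w)-U_{r-1}(ww')=\partial\mu(w,w')+\kappa\,\alpha_{w'}\tilde\alpha_w(\Omega P_{r-3}+S_{r-2}).$$

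On the other hand, (2) gives

$$\mathbf d_w(\nu(w'))=-\operatorname{tr}(ww')P_{r-1}+\operatorname{tr}(w')U_{r-1}(w)-\sigma_{w'}U_{r-2}(w).$$

Therefore **d**_w(ν(w′))=∂μ(w,w′)+K(w,w′), where

$$K(w,w')=-\operatorname{tr}(ww')P_{r-1}+U_{r-1}(ww')+\kappa\,\alpha_{w'}\tilde\alpha_wP_{r-2}.$$

Conjugation sends h_M, σ_M, α_M to h_{Mᵗ}, σ_{Mᵗ}, α̃_{Mᵗ}. So the conjugate of K(w′,w) is K(w,w′). Since ν is real, it follows that $\mathbf d_{w'}(\nu(w))=\bar\partial\,\overline{\mu(w',w)}+K(w,w')$. Subtracting proves (ii).

(iii) The forms h_v, σ_v for x equal h_{v′}, σ_{v′} for y. Hence S_l=0 for l>j, which gives the formula for φ. For ν, consider the terms

$$\mathbf d\log\det v'\cdot S_l-\mathbf d\sigma_v\cdot S_{l-1}.$$

They vanish for l>j by degree. They vanish for l=j because σ_v^j is det v′ times a form independent of v. Multiply by Ω^{r−1−l} and sum over l<r. ∎

## 3. The currents ξ_T(v)

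For linearly independent x∈(L′)^r put, as in [GS],

$$\xi(x,v)=\int_1^\infty\nu(x,tv)(tv)\,\frac{dt}t .$$

For r=1 this is Kudla's function ∫₁^∞exp(−tv|s_x|²)dt/t. For r=0 put ξ=0.

If x has rank j<r, write x=yM, where y is a ℤ-basis of Σℤx_i. With v′=MvMᵗ, put

$$\xi(x,v)=\xi(y,v')\,\Omega^{r-j}-\log\frac{\det v}{\det v'}\;\varphi(y,v')\,\Omega^{r-j-1}.\tag5$$

This does not depend on the choice of y, and ξ(xA,v)=ξ(x,AvAᵗ) for A∈GL_r(ℤ). Set

$$\xi_T(v)=\sum_{Q(x)=T}\xi(x,v)\,\mathfrak e_x,$$

and define φ_T and ν_T in the same way.

**Lemma 5.** These integrals and sums converge as currents. We have dd^cξ_T(v)+Z_T=φ_T(v). Along any smooth path from v₀ to v₁,

$$\xi_T(v_1)-\xi_T(v_0)\equiv-\int_{v_0}^{v_1}\nu_T.\tag6$$

*Proof.* First let x be independent. Near D_x, which may be empty, the sections s_i give part of a holomorphic coordinate system. So e^{−th_v} has local L¹-norm O(t^{−r}).

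Replace v and all tangent vectors by t times themselves. Then P_{r−1}, ν and μ are O(t^{r−1}e^{−th_v}), hence O(1/t) in L¹_loc. Thus the integral defining ξ converges. The Gaussian S_r tends to δ_{D_x}, so φ(x,tv)→δ_{D_x}. Integrating Lemma 4(i) in t gives the Green equation for x.

For (6), apply Stokes' theorem and Lemma 4(ii) to the surface swept out by tv, with 1≤t≤R and v on the path. The edge t=R contributes O(1/R). The integrals of μ converge in L¹_loc as R→∞. This proves (6) for x.

For dependent x, both identities follow from those for y and Lemma 4(iii). The one extra term in (6) is the path integral of log(det v/det v′)·dd^cν(y,v′)Ω^{r−j−1}, which is dd^c-exact.

Finally, fix T and let z and v range over compact sets. By (1), h_v≥c|x|²−C. The logarithm in (5) is O(1+|x|), since 1≤|∧^jM|≪|x|^j. By covariance, the other factors have polynomial size in x. So all but finitely many terms are smooth, with Gaussian decay in x together with their derivatives. The same holds for the primitives just constructed. These are Γ-equivariant in x, so we may sum over x. ∎

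## 4. Two theta series

Define

$$\Theta_r=\sum_T\varphi_T(v)\,q^T,\qquad \beta_r=-\sum_T\nu_T(v)\big(\tfrac i2\,d\bar\tau\big)\,q^T .$$

Thus β_r is a (0,1)-form on ℍ_r with values in A^{r−1,r−1}⊗W_r. By (1),

$$|e^{-h_v}q^{Q(x)}|=\exp\big(-\pi\operatorname{tr}((x,x)_zv)\big),\tag7$$

so both series converge with all derivatives and are real analytic. Since ∂̄_τv=(i/2)dτ̄, Lemma 4 gives

$$\bar\partial_\tau\Theta_r=dd^c\beta_r,\qquad \bar\partial_\tau\beta_r=0\ \text{ in }E_r.\tag8$$

**Lemma 6** (cf. [KM2], [GS]). Θ_r and the differential form β_r are modular of weight k.

*Proof.* Fix z. For a polynomial P on (z^⊥)^r put

$$\mathcal W_vP=\exp\Big(-\frac1{8\pi}\sum_{i,j}(v^{-1})_{ij}(\partial_{x_i},\partial_{x_j})\Big)P,\qquad \theta(\tau;P)=\det v\sum_x(\mathcal W_vP)(x_+)e^{-h_v}q^{Q(x)}\mathfrak e_x .$$

Let J be the usual r×r automorphy matrix of γ at τ. The classical theta transformation formula is

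$$\theta(\gamma\tau;P)=\det(J)^{k-2}\rho_r(\gamma)\,\theta\big(\tau;P(\,\cdot\,J^t)\big).\tag9$$

It follows by Poisson summation for P=e(Σ(x_i,λ_i)) and Taylor expansion in λ. For r=1 see [Bo, Thm. 4.1].

The form a_i is linear in x_i and depends only on (x_i)₊. Let Z be a local holomorphic frame of the tautological bundle. Then Ω=dd^c log|(Z,Z̄)|, which gives Σκ∇s_e∧$\overline{\nabla s_e}$=−4πΩ, with e running over an orthonormal basis of z^⊥. Hence 𝒲₁σ_i=σ_i+Ω.

Put p=Πσ_i. Define a symmetric matrix C of form-valued polynomials by

$$\sigma_v^{r-1}/(r-1)!=\det v\cdot\operatorname{tr}(v^{-1}C).$$

Then p(xA)=det(A)²p(x) and C(xA)=det(A)²A⁻¹C(x)A⁻ᵗ. By (3) and covariance,

$$\Theta_r=\theta(\tau;p),\qquad \beta_r=-\tfrac i2\operatorname{tr}\big(v^{-1}d\bar\tau\,v^{-1}\,\theta(\tau;C)\big).$$

Under γ the matrix v⁻¹dτ̄v⁻¹ becomes J(v⁻¹dτ̄v⁻¹)Jᵗ. Now apply (9). ∎

## 5. Solving ∂̄ with rapid decay

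Let τ_{[j]} be the upper left j×j block of τ. Write v=m·diag(t₁,…,t_r)·mᵗ with m lower unipotent, so that det v_{[j]}=t₁⋯t_j. Put t₀=1. A *Siegel set* 𝔖 is given by bounds on u, on m, and on the ratios t_i/t_{i+1} for 0≤i<r.

For 0≤j<r, let G_{r,j}⊂G_r be the Klingen parabolic subgroup. It is generated by G_j, the translations, and the maps τ↦AτAᵗ with $A=\left(\begin{smallmatrix}1_j&0\\ *&*\end{smallmatrix}\right)\in \mathrm{GL}_r(\mathbb Z)$. We use two standard facts of reduction theory.

**(R1)** A large Siegel set meets every orbit. For any 𝔖, only finitely many γ have 𝔖∩γ⁻¹𝔖≠∅.

**(R2)** On 𝔖∩γ⁻¹𝔖 we have t_i(γτ)≍t_i(τ). If γ∉G_{r,j}, then also t_{j+1}≍t_j there.

For (R2), note that on 𝔖 the form (cτ+d)v⁻¹(cτ̄+d)ᵗ on ℤ^{2r} is comparable to Σ(t_ic_i²+t_i⁻¹d_i²), and compare successive minima. In particular, J and J⁻¹ are polynomially bounded in t_r on 𝔖∩γ⁻¹𝔖.

Call a Fréchet-valued function or form F *negligible* if t_r^aF is bounded on every Siegel set for every a. Write F≈F′ if F−F′ is negligible. Cusp forms are negligible. A holomorphic modular form f satisfies f≈(Φf)(τ_{[r−1]}), where Φ is the Siegel operator.

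**Lemma 7.** Let k′>r+1 and let E be a Fréchet space. Let F be a smooth, ∂̄_τ-closed, negligible (0,1)-form with values in E⊗W_r, modular of weight k′. Then F=∂̄_τU for a smooth negligible modular function U.

*Proof.* First let E=ℂ. Pass to the quotient of ℍ_r by a torsion-free principal congruence subgroup, with the complete Siegel metric. The canonical bundle has weight r+1. So our bundle is the canonical bundle tensored with one whose curvature is a positive constant times the Kähler form times the identity.

The form F is square integrable. The Hörmander–Andreotti–Vesentini theorem [De, Ch. VIII, Thm. 4.5] gives a solution with ‖U‖₂≪‖F‖₂. The solution of least norm is smooth, linear in F, and G_r-invariant.

On Euclidean balls 𝔅_τ of a fixed small radius, the Bochner–Martinelli formula gives

$$|U(\tau)|\ll\|U\|_{L^2(\mathfrak B_\tau)}+\sup_{\mathfrak B_\tau}|F|.\tag{10}$$

For τ∈𝔖 these balls lie in a larger Siegel set. There the Petersson density det(v)^{k′−r−1} is bounded below. Hence U is bounded on each Siegel set and tends to 0 as t_r→∞.

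Let ℓ be the level of L. For τ∈𝔖, the function Y(ζ)=U(τ+diag(0,…,0,ζ)) has period ℓ. The region |Re ζ|≤ℓ/2, Im ζ≥−t_r/2 stays in a fixed Siegel set. On it,

$$\partial Y/\partial\bar\zeta=O\big((t_r+\operatorname{Im}\zeta)^{-a}\big)\quad\text{for every }a.$$

Apply the Cauchy–Pompeiu formula with the periodic kernel 1/(e(ζ/ℓ)−1). The vertical sides cancel. The side at infinity contributes nothing, because Y→0. On the bottom side the kernel is O(e^{−πt_r/ℓ}). So for large t_r,

$$|U(\tau)|=|Y(0)|\ll e^{-\pi t_r/\ell}+t_r^{1-a}.$$

Thus U is negligible.

Now let E be arbitrary. By (10) and the Hahn–Banach and Riesz theorems, the scalar functional F↦U(τ) is the sum of an L² pairing and an integral against a finite measure on the closed ball. Both integrals make sense for negligible E-valued F, and they define U(τ)∈E⊗W_r.

For each λ∈E′, the function λ(U) is then the least-norm solution for λ(F). Weakly smooth maps to a Fréchet space are smooth, and weakly bounded sets are bounded. So U has the required properties. ∎

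## 6. A modular primitive of β_r

From now on β_r is viewed in E_r. Wedging with Ω maps E_j to E_{j+1}, and Θ_j defines an E_{j+1}-valued function. Objects of genus j are evaluated at τ_{[j]}, and ι: W_j→W_r appends zeros.

By (7), the terms of Θ_r and β_r with x_r≠0 have negligible sum. So Lemma 4(iii) gives

$$\Theta_r\approx\iota\,\Theta_{r-1}\Omega,\qquad \beta_r\approx\iota\big(\beta_{r-1}\Omega-\bar\partial_\tau\log t_r\cdot\Theta_{r-1}\big).\tag{11}$$

### 6.1. Large weight

**Proposition 8.** Let f be a scalar holomorphic Siegel modular form of genus r, level one and even weight l≥0, with k+l>r+1. Put f_j=Φ^{r−j}f and **B**₀=0. For 1≤j≤r there are smooth modular functions **B**_j: ℍ_j→E_j⊗W_j of weight k+l with

$$\bar\partial_\tau\mathbf B_j=f_j\beta_j,\qquad \mathbf B_j\approx\iota\big(\mathbf B_{j-1}\Omega-\log t_j\cdot f_{j-1}\Theta_{j-1}\big).\tag{12}$$

They are O(log(2+t_j)) on Siegel sets, and can be chosen orthogonal to cusp forms.

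*Proof.* By induction assume that **B**_j is constructed for j<r. For 0≤j<r define on ℍ_r

$$b_j=\iota\big(\mathbf B_j\,\Omega^{r-j}-\log(t_{j+1}\cdots t_r)\,f_j\Theta_j\,\Omega^{r-j-1}\big),\qquad b=b_{r-1}.$$

By (8), Θ_{r−1} is holomorphic as an E_r-valued function. So (11) gives

$$\bar\partial_\tau b\approx f\beta_r.\tag{13}$$

*Step 1: b_j is invariant under G_{r,j}.* The product t_{j+1}⋯t_r=det v/det v_{[j]} is invariant. For F modular of genus j, the function ιF(τ_{[j]}) is also invariant, as we check on generators.

- The group G_j acts by ρ_j⊗1.
- A translation acts on 𝔢_{(μ,0)} through its upper left block.
- The matrices A fix both τ_{[j]} and (μ,0).

*Step 2: b|γ−b is negligible on 𝔖∩γ⁻¹𝔖 for every γ.* For 1≤i<r, formulas (11) and (12) in genus i give

$$b_i-b_{i-1}=O\big(t_i^{-a}\log(2+t_r)\big)\quad\text{on }\mathfrak S,\text{ for all }a.$$

Summing over i>j gives

$$b-b_j=O\big(t_{j+1}^{-a}\log(2+t_r)\big).\tag{14}$$

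If γ lies in no G_{r,j}, then the overlap is relatively compact by (R2), and there is nothing to prove. Otherwise let j be maximal with γ∈G_{r,j}. By (R2), t_{j+1}≍t_r at both τ and γτ. By Step 1,

$$b|\gamma-b=(b-b_j)|\gamma-(b-b_j).$$

Both terms are negligible by (14).

*Step 3: patching.* Choose a smooth function χ supported in a Siegel set, with Σ_γχ∘γ=1 and with polynomially bounded first derivatives. To obtain it, take a product of cutoffs in the coordinates u, m, t_i/t_{i+1} and divide by its sum over G_r, using (R1) and (R2).

The function b̂=Σ_γ(χ∘γ)·(b|γ) is smooth and modular. On a Siegel set the sum is finite. We have

$$\hat b-b=\sum_\gamma(\chi\circ\gamma)(b|\gamma-b),$$

$$\bar\partial_\tau\hat b-f\beta_r=\sum_\gamma(\chi\circ\gamma)\,(\bar\partial_\tau b-f\beta_r)|\gamma+\sum_\gamma\bar\partial_\tau(\chi\circ\gamma)\,(b|\gamma-b).$$

Both expressions are negligible, by (13) and Step 2. The second is modular, and it is closed by (8). Lemma 7 writes it as ∂̄_τU with U modular and negligible. Then **B**_r=b̂−U satisfies (12).

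The growth bound follows from (11) and (12). So Petersson products with cusp forms converge. Subtracting the cuspidal projection preserves (12). ∎

### 6.2. Arbitrary weight

Choose scalar forms f¹,…,f^e of a common even weight l>r+1−k with no common zero on the Satake compactification. They exist by the Baily–Borel theorem, and Σ|f^i|²≍1 on Siegel sets. Define

$$\mathcal Z=\{(c_{ij}):\ c_{ij}=-c_{ji}\in M_{k+2l},\ \ f^ic_{jm}+f^jc_{mi}+f^mc_{ij}=0\},$$

$$\mathcal Z_0=\{(f^iF_j-f^jF_i):\ F_i\in M_{k+l}\},\qquad \mathcal O=\mathcal Z/\mathcal Z_0 .$$

The space 𝒪 is finite-dimensional. Any choice of the f^i may be used in Theorem 1(d).

**Proposition 9.** There exist a subspace N⊂E_r with dim N≤dim 𝒪 and dd^cN=0, and a smooth modular function **B**: ℍ_r→E_r⊗W_r of weight k, such that

$$\bar\partial_\tau\mathbf B=\beta_r \bmod N,\qquad \mathbf B=O(\log(2+t_r))\ \text{ on Siegel sets}.$$

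If n>2r, one can take N=0.

*Proof.* If n>2r, then k>r+1, and we apply Proposition 8 with f=1.

In general, let **B**^i be the genus r solution for f^i, and put c_{ij}=f^i**B**^j−f^j**B**^i. These functions are holomorphic and of logarithmic growth, so c∈𝒵⊗E_r. Choose a complement 𝒞 of 𝒵₀ in 𝒵. After changing the **B**^i by elements of M_{k+l}⊗E_r, we may assume c∈𝒞⊗E_r. Then c∈𝒞⊗N for a subspace N with dim N≤dim 𝒪.

By (8), the function F_i=dd^c**B**^i−f^iΘ_r is holomorphic, so it lies in M_{k+l}⊗A^{r,r}. Moreover dd^c c_{ij}=f^iF_j−f^jF_i. Thus dd^c c lies in (𝒵₀∩𝒞)⊗A^{r,r}=0. Taking N minimal, we get dd^cN=0.

Put

$$\mathbf B=\sum_i\overline{f^i}\,\mathbf B^i\Big/\sum_i|f^i|^2 .$$

This has weight k and logarithmic growth. Modulo N we have f^j**B**=**B**^j, hence f^j∂̄_τ**B**=f^jβ_r, for every j. Since the f^j have no common zero, the claim follows. ∎

By (8), H=Θ_r−dd^c**B** is holomorphic. By its growth it is a finite sum H=ΣF_a⊗ω_a, where the F_a are a basis of M_k and the ω_a are closed (r,r)-forms.

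**Lemma 10.** One can choose **B** so that all ω_a are harmonic. If n>2r, the solutions of Proposition 8 for f=1 that are orthogonal to cusp forms already have this property.

*Proof.* The Kähler identities give Δω_a=c·dd^cΛω_a for a constant c.

Suppose X is not compact. An elliptic operator with analytic coefficients on a connected noncompact manifold is surjective on smooth sections (Malgrange–Lax [Na, §3.10]). So we can solve Δψ_a=cΛω_a. If X is compact, we solve this up to a harmonic form, which dd^c kills.

In both cases ω_a−dd^cψ_a is harmonic. So it suffices to replace **B** by **B**+ΣF_a⊗ψ_a.

For the second claim put H_j=Θ_j−dd^c**B**_j, with H₀=1. By (11) and (12), H_j≈ιH_{j−1}Ω. Since Δ commutes with wedging by Ω, induction shows that ΔH_j is a cusp form.

For a cusp form F we have ⟨H_j,F⟩=⟨Θ_j,F⟩, the Kudla–Millson lift of F. This lift is harmonic [KM1, Thm. 4.1]. (By Kuga's lemma and the correspondence of Casimir operators, Δ acts termwise on Θ_j as an affine function of the symplectic Casimir operator. The term x=0 shows that this affine function kills holomorphic forms of weight k.)

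So ΔH_j is a cusp form orthogonal to all cusp forms, and it vanishes. ∎

## 7. Proof of Theorem 1

Take **B** and N as in Proposition 9 and Lemma 10.

**The function B.** Lift **B** to a smooth function B′ with values in A^{r−1,r−1}⊗W_r. This is possible because C^∞(ℍ_r,E)=C^∞(ℍ_r)⊗̂E, and completed projective tensor products preserve surjections of Fréchet spaces [Tr, Chs. 43, 44, 50].

Then B=Σ_γ(χB′)|γ is a smooth modular lift. It is smooth and periodic in u, so its Fourier series converges in C^∞.

**Parts (a) and (b).** The equation ∂̄_τ**B**=β_r mod N says that **d**B_T=−ν_T in E_r/N. By (6), the class of ξ_T(v)−B_T(v) modulo ≡ and N is independent of v. Put

$$g_T=\xi_T(1)-B_T(1).$$

Then (b) holds. By Lemma 5, dd^c g_T+Z_T=φ_T(1)−dd^cB_T(1). This is the T-th coefficient of H, which proves (a).

It remains to treat T that are not positive semidefinite. Both ξ_T and B_T are covariant under GL_r(ℤ), so we may assume T_{rr}<0. Let v=diag(1,…,1,t) with t→∞.

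By (1), every x with x_r≠0 and Q(x_r)≤0 satisfies

$$h_v\ge h_1+\pi(t-1)(x_r,x_r)_z.\tag{15}$$

So ξ_T(v) is smooth and tends to 0 in C^∞. The class of B_T(v) is O(e^{2πT_{rr}t}log t), so it also tends to 0.

Thus the constant class of ξ_T(v)−B_T(v) in the Hausdorff space E_r/N is zero. We may therefore replace g_T by 0. Part (a) is unaffected, since Z_T=H_T=0.

**Part (c).** Use the solutions of Proposition 8 for f=1 that are orthogonal to cusp forms. Then N=0. Let T=T′⊕0, and let v be as above. By (5) and (15),

$$\xi_T(v)=\iota\big(\xi_{T'}(1)\Omega-\log t\cdot\varphi_{T'}(1)\big)+o(1),$$

where the error is smooth and tends to 0 in C^∞. By (12), in E_r we have

$$B_T(v)=\iota\big(B_{T'}(1)\Omega-\log t\cdot\varphi_{T'}(1)\big)+o(1).$$

So g_T−ιg_{T′}Ω is congruent to smooth forms whose class in E_r is constant and tends to 0. Hence g_T≡ιg_{T′}Ω.

For uniqueness, take two solutions that agree in lower genus. The difference of the two functions B has Fourier coefficients in E_r that are independent of v. They vanish unless T>0, because every singular T is GL_r(ℤ)-equivalent to some T′⊕0. So the difference is a cusp form orthogonal to cusp forms, and it is zero in E_r. By (b), the two families g_T are congruent.

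**Part (d).** The bound on dim N is in Proposition 9. If r=1 and N=0, then ∂̄_τB=β₁ and dd^cB=Θ₁−H. Both right-hand sides are real analytic, since harmonic forms are analytic. So the product Laplacian on ℍ×D maps B to an analytic function, and B is analytic by elliptic regularity. ∎

The next lemma justifies the description of ≡ given in §1.2.

**Lemma 11.** If r≤n−2, then ∂A^{r−2,r−1}+∂̄A^{r−1,r−2} is closed in A^{r−1,r−1}.

*Proof.* We may assume Γ is neat. Let j: X→X\* be the Baily–Borel compactification, whose boundary has dimension at most 1.

We use the Siu–Trautmann coherence theorem [Si] in the following form. Suppose a coherent sheaf on an n-dimensional complex space is a vector bundle on a manifold outside an analytic subset of dimension d. Then the direct images R^qj_\* of its restriction are coherent for q≤n−d−2.

By the Leray spectral sequence, the Dolbeault groups H^{i,q}(X) are therefore finite-dimensional for q≤n−3. In particular this holds for q≤r−1. Hence H^{2r−1}(F^rA^•) is finite-dimensional, where F is the Hodge filtration.

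Let ψ∈A^{r−1,r−1} satisfy dd^cψ=0. Then ∂ψ is a cocycle in F^rA^•. For ψ in a subspace of finite codimension, we thus have ∂ψ=dψ′ and ∂̄ψ=dψ″, with ψ′∈F^r and ψ″∈F̄^r.

The de Rham cohomology of X is finite-dimensional. So on a further subspace of finite codimension, the closed form ψ−ψ′−ψ″ is exact. Its (r−1,r−1)-component is ψ, so ψ∈∂A+∂̄A.

Thus the continuous map ∂+∂̄ has image of finite codimension in the Fréchet space ker dd^c. By the open mapping theorem this image is closed. ∎

## 8. Modular curves

### Proof of Corollary 2

Here L′ is the lattice of integral binary quadratic forms, with quadratic form −disc/4, and D=ℍ. We have

$$|s_Q|^2=\pi|Q(z,1)|^2/y^2,\qquad \Omega=dd^c\log y^2 .$$

By [EZ, §§3, 5], the holomorphic forms for ρ₁ make up a free ℂ[E₄,E₆]-module with generators of weights 7/2 and 11/2. So M_{3/2}, M_{27/2} and M_{51/2} have dimensions 0, 2 and 4.

Take f¹=E₄³ and f²=E₆². Then 𝒵=M_{51/2}. The map M_{27/2}²→𝒵 that defines 𝒵₀ has kernel isomorphic to M_{3/2}=0. So it is onto, and 𝒪=0. Also H=0.

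To identify the g_T, run §6 with a smaller Fréchet space in place of E₁. Use the smooth invariant functions that are O(e^{εy}) on the standard fundamental domain for every ε>0. This is allowed because (Q,Q)_z≫(a²+b²+c²)/y² there, so the nonzero terms of β₁ have sum O((y²/v)^m) for every large m.

The functions ξ_T(1) grow at most polynomially as y→∞. Hence g_T=O(e^{εy}) for large y. A harmonic function of j∈ℂ that is O(|j|^ε) is constant. So the equation dd^c g_T+Z_T=0 gives, up to additive constants,

$$g_{d/4}=-\sum_{Q\in\mathrm{SL}_2(\mathbb Z)\backslash\mathcal Q_{-d}}\frac1{\omega_Q}\log|j(z)-j(z_Q)|^2\quad(d>0),\qquad g_0=-\log\big(y^2|\eta(z)|^8\big).$$

Therefore 2i∂_z g_{d/4}=F_d for all d. From ∂_z log|s_Q|²=iQ_z/Q(z,1) we get −2i∂_zξ_{d/4}(4v)=F̃_d.

Thus A\* is the sum of the two components of −2i∂_zB(4τ,z). It is real analytic, its coefficients extend smoothly across the CM points, and its series converges with all derivatives. It has weight 3/2 for Γ₀(4) in τ, and weight 2 for SL₂(ℤ) in z. ∎

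### Proof of Proposition 3

Here L′/L=ℤ/12ℤ. The function

$$F=\eta(\tau)\sum_{\mu\bmod 12}\left(\tfrac{12}{\mu}\right)\mathfrak e_\mu=\sum_{m>0}c(m)q^m$$

is a cusp form of weight 1/2 for the dual of ρ₁. Its Borcherds product is

$$\Psi(z)=e(z/12)\prod_{(m,6)=1}\big(1-e(mz)\big)=\frac{\eta(z)\eta(6z)}{\eta(2z)\eta(3z)} .$$

By [Bo, Thm. 13.3], the integral of (F·β₁)∧dτ over SL₂(ℤ)∖ℍ is a nonzero multiple of log|Ψ(z)|, plus a constant. In particular it is not identically zero.

Suppose Theorem 1 held with N=0. Then ∂̄_τB=β₁, and B_{−m}=ξ_{−m} for m>0. By Stokes' theorem, the integral over the fundamental domain truncated at height t equals

$$\pm\sum_{m>0}c(m)\cdot\xi_{-m}(t).$$

By (1) this tends to 0 as t→∞, for every z. This is a contradiction. ∎
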